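\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\setlist[enumerate]{itemsep=0mm,label=(\roman*)}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
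\newcommand{\cCO}{\mathcal{CO}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\minid}{\trianglelefteqslant_m}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The Ellis group of an NIP group\\ does not depend on the model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assume $G$ is a group definable in a structure $M$ and $M \preccurlyeq N$. We prove that if the theory of $M$ has NIP, then the Ellis groups of the flows $S_{\ext,G}(M)$ and $S_{\ext,G}(N)$ are isomorphic, together with their $\tau$-topologies. This settles a problem going back to Newelski, and it removes the assumptions of o-minimality and compactness from a theorem in Malinowski's thesis. The same conclusion holds for the ordinary type spaces $S_G(M)$ and $S_G(N)$.

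The proof is local, so it also applies to flows determined by NIP formulas in an arbitrary theory. It shows that a minimal ideal over $N$, acted on by the smaller group, is a proximal extension of a minimal ideal over $M$. The tools are a relative form of the strong Baire property and the $(p,q)$-theorem.
\end{abstract}

\section{Introduction}

To every group $G$ definable in a structure $M$, Newelski \cite{New09} attached the Ellis group of the flow $S_{\ext,G}(M)$ of ultrafilters of externally definable subsets of $G$. For stable $M$ this is the group of generic types, which is the same over all models. In general the construction depends on $M$ twice, through the acting group and through the algebra of sets, and Newelski \cite{New12} raised the problem of comparing its outcomes over different models. Without further assumptions the Ellis group can grow with the model. Whether it is an invariant of the theory under NIP is asked, for instance, by Basso and Zucker \cite[Question 11.10]{BZ24}. We prove that it is.

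The comparison problem is the subject of Malinowski's thesis \cite{Mal23}, which is our starting point. Malinowski computes the Ellis group of any algebra of sets with the \emph{strong Baire property} (nowhere dense boundary) in a precompact topological group. He deduces in \cite[Subsection 4.3.1]{Mal23} that the Ellis groups over $M$ and $N \succcurlyeq M$ are isomorphic when $M$ is o-minimal and $G^N$ is compact. He also explains in \cite[Subsection 4.4]{Mal23} why the computation does not reach beyond precompact groups.

Several other cases are known. Chernikov and Simon \cite{CS18} proved that the Ellis group of a definably amenable NIP group is $G/G^{00}$, a description which fails for $SL_2(\mathbb{R})$ by \cite{GPP15}. Jagiella \cite{Jag18} obtained independence of the model for certain NIP groups with a suitable decomposition, with applications to o-minimal expansions of real closed fields. Yao and Zhang \cite{YZ26} obtained it for all groups definable over $\mathbb{Q}_p$ or over an o-minimal expansion of the real field. Conant and Pillay \cite[Theorem 6.7]{CP24} treated a single stable formula. Under extra hypotheses on the minimal ideals over $N$, the Ellis group over $M$ is known to be a subquotient \cite{New12} or a subgroup \cite{MN22} of the one over a suitable extension $N$. For general NIP groups, the Ellis group is Hausdorff by \cite{CGK26,BZ24}, and Stonestrom \cite{Sto26} bounded its cardinality by $2^{|T|}$. The absoluteness theorem of \cite{KNS19} concerns a different flow, that of the automorphism group of a monster model.

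We compare the two Ellis groups without computing either of them. Each is the automorphism group of a minimal ideal, say $I$ over $M$ and $I'$ over $N$. In one direction we lift the algebra of clopen subsets of $I$ to $N$, in the spirit of \cite{New12,MN22,Mal23}. The lifted flow need not be minimal, a difficulty pointed out in \cite[Subsection 3.3]{Mal23}. However, NIP forces the lifted sets to have the strong Baire property \emph{over the original algebra}, and this is enough to lift automorphisms. No group topology is involved. In the other direction we regard $I'$ as a flow of the smaller group, as is done in the stable case in \cite{CP24}, and show that its finite patterns already occur in $I$. Here we use the $(p,q)$-theorem, whose relevance to NIP groups was shown in \cite{CS18}.

Our results are the following.
\begin{itemize}[label=--,itemsep=0mm]
\item In an NIP theory the Ellis group of $S_{\ext,G}(M)$, with its $\tau$-topology, does not depend on $M$. Neither does the Ellis group of $S_G(M)$; see Corollary~\ref{cor:nip}.
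\item The same holds locally in any theory, for instance for the algebra generated by one set whose two-sided translates form a VC class; see Corollary~\ref{cor:local}.
\item The isomorphism is induced by a proximal extension $I' \to I$; see Theorem~\ref{thm:main}, which is the main theorem. For external types, $I$ is recovered as the only subflow of $I'$ minimal for the smaller group; see Corollary~\ref{cor:copy}.
\item The $\tau$-topology has weight at most $|T|$; see Corollary~\ref{cor:weight}.
\end{itemize}

Section 2 fixes the notation and the class of algebras we work with. Section 3 develops the relative strong Baire property. Section 4 contains the main theorem and its applications.

\section{Preliminaries}

\subsection{Topological dynamics}

The material of the first two subsections is standard; see \cite{Aus88,Gla76} and \cite[Section 2]{Mal23}. In both of them $G$ is a discrete group.

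Flows are compact Hausdorff and subflows are non-empty. In a minimal flow, finitely many translates of any non-empty open set cover the space. The semigroup $\beta G$ acts on each $G$-flow $X$ by $px = \lim_{g \to p} gx$, and morphisms of flows commute with this action. If $\cM$ is a minimal left ideal of $\beta G$ and $x \in X$, then $\cM x$ is a minimal subflow of $X$.

Points $x,x' \in X$ are \emph{proximal} if the orbit closure of $(x,x')$ meets the diagonal of $X^2$, that is, if $px = px'$ for some $p \in \beta G$. A surjective morphism $\rho : Z \to X$ is a \emph{proximal extension} if any two points with the same image are proximal. We do not require $Z$ to be minimal.

\begin{remark} \label{rem:prox}
Assume $X$ is a minimal $G$-flow.
\begin{enumerate}
\item If $f,f' : X \to X'$ are morphisms and $f(x),f'(x)$ are proximal for some $x \in X$, then $f = f'$.
\item If $\rho : Z \to X$ is a proximal extension, then $Z$ has a unique minimal subflow.
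\item Let $\rho : Z \to X$ be a proximal extension, $v$ an idempotent in a minimal left ideal $\cM$ of $\beta G$, and $p \in v\cM$. If $p$ and $v$ act in the same way on $X$, then they act in the same way on $Z$.
\end{enumerate}
\end{remark}

\begin{proof}
(i) If $pf(x) = pf'(x)$, then $f$ and $f'$ agree at $px$, hence on its orbit closure $X$.

(ii) Any two minimal subflows of $Z$ map onto $X$. So some point of the first is proximal to a point of the second, and the two subflows intersect.

(iii) Let $\zeta \in Z$. The points $p\zeta$ and $v\zeta$ have the same image, so $qp\zeta = qv\zeta$ for some $q \in \beta G$. As $qv \in \cM$, there is $q' \in \beta G$ with $q'qv = v$. Since $vp = p$, we get
\[
p\zeta = vp\zeta = q'qvp\zeta = q'qp\zeta = q'qv\zeta = v\zeta. \qedhere
\]
\end{proof}

\subsection{Algebras of sets and their Ellis groups}

A \emph{$G$-algebra} is a Boolean algebra $\bB$ with an action of $G$ by automorphisms. Its Stone space $S(\bB)$ is a $G$-flow, and homomorphisms of $G$-algebras dualize to morphisms of flows. We write $[C]$ for the clopen set determined by $C \in \bB$ and $\cCO(X)$ for the algebra of clopen subsets of $X$. We put $C^1 = C$ and write $C^0$ for the complement of $C$, with the same convention for formulas. For $\zeta \in S(\bB)$ and $C \in \bB$, let
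\[
d_\zeta(C) = \{ g \in G : g^{-1}C \in \zeta \}.
\]
For fixed $\zeta$ this is a homomorphism of $G$-algebras $\bB \to \cP(G)$, where $G$ acts on $\cP(G)$ by left translation. For fixed $C$ it is a morphism of flows $S(\bB) \to 2^G$, where $2^G$ is $\cP(G)$ with the product topology and the action $g \odot A = Ag^{-1}$.

A $G$-subalgebra $\cA \le \cP(G)$ is \emph{d-closed} if $d_q[\cA] \subseteq \cA$ for all $q \in S(\cA)$. In this case $S(\cA)$ is a semigroup under
\[
p \ast q = \{ A \in \cA : d_q(A) \in p \}.
\]
The product is continuous in $p$, and $\hat g \ast q = gq$, where $\hat g$ is the principal ultrafilter of $g \in G$. The minimal subflows $I$ of $S(\cA)$ are its minimal left ideals, written $I \minid S(\cA)$. Such $I$ contains an idempotent $u$. We then have $p \ast u = p$ for $p \in I$, and $uI := u \ast I$ is a group, called the \emph{Ellis group} of $S(\cA)$. It carries the \emph{$\tau$-topology}: $k \in uI$ is in the closure of $P \subseteq uI$ if there are nets $g_i \in G$, $l_i \in P$ with $\hat g_i \to u$ and $g_il_i \to k$. Up to topological isomorphism, $uI$ does not depend on $I$ and $u$.

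For arbitrary $\cA \le \cP(G)$, let $\cA^d$ be the smallest d-closed $G$-algebra containing $\cA$. By a result of Newelski \cite[Subsection 2.3]{Mal23}, the enveloping semigroup of $S(\cA)$ is isomorphic to $S(\cA^d)$, simultaneously as a semigroup and as a flow. Thus the Ellis group of $S(\cA)$ is that of $S(\cA^d)$.

We will use the familiar description of the Ellis group by flow automorphisms. For $B \subseteq \Aut(I)$, let $\Gamma_B \subseteq I^2$ be the closure of the union of the graphs of the members of $B$.

\begin{lemma} \label{lem:aut}
Assume $\cA$ is d-closed, $I \minid S(\cA)$ and $u \in I$ is an idempotent. For $q \in I$, define $r_q : I \to I$ by $r_q(p) = p \ast q$.
\begin{enumerate}
\item Every endomorphism of the flow $I$, in particular every $r_q$, is an automorphism. The map $k \mapsto r_k^{-1}$ is a group isomorphism $uI \to \Aut(I)$.
\item Transfer the $\tau$-topology to $\Aut(I)$ by this map. Then $\alpha \in \Aut(I)$ is in the closure of $B \subseteq \Aut(I)$ if and only if the graph of $\alpha$ meets $\Gamma_B$, if and only if it is contained in $\Gamma_B$.
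\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $k,l \in uI$ we have $r_k \circ r_l = r_{l \ast k}$, $r_u = \id$ and $r_k(u) = k$. So $k \mapsto r_k^{-1}$ is a well defined injective homomorphism. An endomorphism $f$ of $I$ satisfies $f(p \ast u) = p \ast f(u)$ for principal $p$, hence by continuity for all $p \in S(\cA)$. Therefore $f = r_{f(u)}$ and $f(u) = u \ast f(u) \in uI$.

(ii) The last two conditions are equivalent because the graph of $\alpha$ is a minimal subflow of $I^2$ and $\Gamma_B$ is closed and invariant. Inverting automorphisms only reflects their graphs, so we may work with $k \mapsto r_k$. Let $P \subseteq uI$ and $B = \{ r_l : l \in P \}$. Let $\Gamma'$ be the closure of $\{ (\hat g, gl) : g \in G,\ l \in P \}$ in $S(\cA)^2$. By definition, $k$ is in the closure of $P$ exactly when $(u,k) \in \Gamma'$. Now $\Gamma_B \subseteq \Gamma'$ by continuity, while $(p,q) \mapsto (p \ast u,q)$ maps $\Gamma'$ into $\Gamma_B$ and fixes $(u,k)$. Hence $(u,k) \in \Gamma'$ if and only if $(u,k) \in \Gamma_B$, and this point lies on the graph of $r_k$.
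\end{proof}

\subsection{Algebras defined by NIP formulas}

A sequence $(C_i)$ in a Boolean algebra is \emph{independent} if every finite meet $\bigwedge_i C_i^{\varepsilon_i}$ over distinct indices is non-zero. A formula $\varphi(x;y)$ has \emph{NIP} if for some $k$ no $k$ of its instances are independent. This property is preserved by Boolean combinations, by exchanging the roles of $x$ and $y$, and by substituting definable functions or parameters for $y$; see \cite[Chapters 2 and 6]{Sim15}.

We need the case $p=q=k$ of Matou\v{s}ek's $(p,q)$-theorem. The hypothesis of that theorem, that the dual shatter function is $o(m^k)$, follows from the first assumption below by the Sauer--Shelah lemma.

\begin{fact}[\cite{Mat04}] \label{fact:pq}
Assume $\cF$ is a family of subsets of a set and $k \ge 2$. Assume that no $k$ members of $\cF$ are independent and that any $k$ or fewer members have a common point. Then there is $n$ such that for every finite $\cF_0 \subseteq \cF$ some set of at most $n$ points meets all members of $\cF_0$.
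\end{fact}

From now on $T$ is a complete theory with a monster model $\fC$, and models are small elementary submodels of $\fC$. We fix a definable group, name the parameters used in its definition, and denote its interpretation in a model $M$ by $G^M$. The variables $x,s,t$, with or without indices, range over this group.

To handle definable and externally definable sets together, we use formulas $\varphi(x;y;z)$ with two finite, possibly empty, tuples of parameter variables. We call $y$ \emph{internal} and $z$ \emph{external}. A \emph{$\varphi$-set over $M$} is a set of the form
\[
\varphi(M;b;c) = \{ a \in G^M : \fC \models \varphi(a;b;c) \},
\]
where $b$ is a tuple from $M$ and $c$ is a tuple from $\fC$.

\begin{definition} \label{def:adm}
A non-empty set $\Delta$ of formulas $\varphi(x;y;z)$ without parameters is \emph{admissible} if:
\begin{enumerate}[label=(\alph*)]
\item each $\varphi \in \Delta$ has NIP as a formula $\varphi(x;yz)$;
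\item $\Delta$ is closed under negation and conjunction, where the parameter variables of the conjuncts are made disjoint and each variable stays internal or external;
\item if $\varphi \in \Delta$, then $\varphi^\dagger(x;y,s;z,t) := \varphi(s \cdot x \cdot t;y;z)$ belongs to $\Delta$.
\end{enumerate}
We denote by $\cA_\Delta(M)$ the family of all $\varphi$-sets over $M$ with $\varphi \in \Delta$.
\end{definition}

\begin{remark} \label{rem:dcl}
If $\Delta$ is admissible, then $\cA_\Delta(M)$ is a d-closed $G^M$-algebra.
\end{remark}

\begin{proof}
It is a $G^M$-algebra by (b) and (c). Let $A = \varphi(M;b;c)$ and $q \in S(\cA_\Delta(M))$, and let $\eta$ be the characteristic function of $d_q(A)$. The formulas $\varphi(gt;b;c)^{\eta(g)}$ in the variable $t$, where $g \in G^M$, define members of $q$. So they have a common solution $t_0$ in $\fC$, and $d_q(A) = \varphi^\dagger(M;b,e;c,t_0)$.
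\end{proof}

\begin{example} \label{ex:adm} \leavevmode
\begin{enumerate}
\item If $T$ has NIP, the set $\Delta$ of all formulas $\varphi(x;y;z)$ is admissible. Here $\cA_\Delta(M)$ is the algebra $\Def_{\ext,G}(M)$ of externally definable subsets of $G^M$, whose Stone space is $S_{\ext,G}(M)$.
\item Let $T$ be arbitrary and let $\Phi$ be a non-empty set of formulas $\varphi(x;y)$ such that each $\varphi(sxt;y)$ has NIP with parameter variables $y,s,t$. Let $\Def_\Phi(M)$ be the $G^M$-algebra generated by the instances of $\Phi$ with parameters in $M$. Declare the variables $y$ internal and close $\Phi$ under (b) and (c). The resulting set $\Delta$ is admissible, and $\cA_\Delta(M)$ consists of Boolean combinations of the sets
\[
\{ a \in G^M : \fC \models \varphi(gat_0;b) \}, \qquad \varphi \in \Phi,\ g \in G^M,\ b \text{ from } M,\ t_0 \in G^{\fC}.
\]
Such a set equals $d_q(g^{-1}\varphi(M;b))$, where $q$ is the ultrafilter given by the type of $t_0$ over $M$. Together with Remark~\ref{rem:dcl}, this shows that $\cA_\Delta(M) = \Def_\Phi(M)^d$.
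\end{enumerate}
\end{example}

\section{The strong Baire property over a subalgebra}

\subsection{Basic properties}

We say that an element $C$ of a Boolean algebra \emph{splits} an element $V$ if both $V \wedge C^1$ and $V \wedge C^0$ are non-zero.

\begin{definition}
Assume $\bA \le \bB$ are Boolean algebras. An element $C \in \bB$ has the \emph{strong Baire property} (SBP) \emph{over} $\bA$ if below every non-zero $U \in \bA$ there is a non-zero $V \in \bA$ which $C$ does not split.
\end{definition}

For algebras of sets, this is the property studied in \cite{Mal23}, taken with respect to the topology with basis $\bA$. If finitely many elements have SBP over $\bA$, then by applying the definition repeatedly we find a non-zero $V \in \bA$ split by none of them.

The next proposition is a form of the classical observation that irreducible extensions of minimal flows are proximal \cite{AG77}.

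\begin{proposition} \label{prop:sbp-prox}
Assume $\bA \le \bB$ are $G$-algebras, $S(\bA)$ is minimal and every element of $\bB$ has SBP over $\bA$. Then the restriction $S(\bB) \to S(\bA)$ is a proximal extension.
\end{proposition}

\begin{proof}
The restriction is onto. Assume $\zeta,\zeta' \in S(\bB)$ both restrict to $p \in S(\bA)$. Given a finite $\cC \subseteq \bB$, take a non-zero $V \in \bA$ split by no member of $\cC$. By minimality there is $g_{\cC} \in G$ with $V \in g_{\cC}p$. The ultrafilters $g_{\cC}\zeta$ and $g_{\cC}\zeta'$ both contain $V$, so they agree on $\cC$. Hence every accumulation point of the net $(g_{\cC}\zeta,g_{\cC}\zeta')_{\cC}$ lies on the diagonal.
\end{proof}

Our source of elements with SBP is the following lemma. Its proof is the usual way of building an independent sequence, as in \cite{Ros74}.

\begin{lemma} \label{lem:cells}
Assume $\bA$ is a Boolean algebra, $\cF \subseteq \bA$ contains no infinite independent sequence and $U \in \bA$ is non-zero. Then there are non-zero $V_1,\ldots,V_n \in \bA$ below $U$ such that no member of $\cF$ splits all of them.
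\end{lemma}

\begin{proof}
For as long as possible, choose $C_1,C_2,\ldots \in \cF$ so that $C_{j+1}$ splits each of the $2^j$ elements $U \wedge C_1^{\varepsilon_1} \wedge \ldots \wedge C_j^{\varepsilon_j}$. All these elements are non-zero, so the sequence is independent and the process stops at some $j \ge 0$. The $2^j$ elements present at that stage are as required.
\end{proof}

\subsection{Ultrapowers of a minimal ideal} \label{ss:ultra}

Fix an admissible $\Delta$, a model $M$ and $I \minid S(\cA_\Delta(M))$, and write $G = G^M$. Let $\bA = \cCO(I)$ and identify $S(\bA)$ with $I$. Then $\bA$ is the union of the families
\[
\bA_\varphi = \{ [A] \cap I : A \text{ is a $\varphi$-set over } M \}, \qquad \varphi \in \Delta.
\]

Let $\cU$ be an ultrafilter on a set $\Lambda$. The group $G^{\cU}$ acts coordinatewise on the ultrapower $\bA^{\cU}$. We regard $G$ and $\bA$ as diagonally embedded in their ultrapowers. Let $\bA^* \subseteq \bA^{\cU}$ consist of the classes $(C_\lambda)_{\cU}$ such that all $C_\lambda$ belong to a single family $\bA_\varphi$. By Definition~\ref{def:adm} (b) and (c), $\bA^*$ is a $G^{\cU}$-subalgebra of $\bA^{\cU}$ containing $\bA$.

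\begin{proposition} \label{prop:ultra}
Every element of $\bA^*$ has SBP over $\bA$. Consequently, for every $G$-algebra $\bB$ with $\bA \le \bB \le \bA^*$, the restriction $S(\bB) \to I$ is a proximal extension of $G$-flows.
\end{proposition}

\begin{proof}
Let $C = (C_\lambda)_{\cU}$ with $C_\lambda \in \bA_\varphi$, and let $U \in \bA$ be non-empty. If sets $[A_i] \cap I$ are independent, then so are the sets $A_i$. Since $\varphi$ has NIP, Lemma~\ref{lem:cells} therefore applies to $\bA_\varphi$ and $U$, giving $V_1,\ldots,V_n$. Each $C_\lambda$ leaves some $V_i$ unsplit. As there are finitely many possibilities, there is $i$ such that either $V_i \subseteq C_\lambda$ for $\cU$-almost all $\lambda$, or $V_i \cap C_\lambda = \varnothing$ for $\cU$-almost all $\lambda$. Thus $C$ does not split $V_i$. The second statement follows from Proposition~\ref{prop:sbp-prox}.
\end{proof}

\section{The Ellis group in elementary extensions}

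We keep $\Delta$, $M$, $G$, $I$ and $\bA$ as in Subsection~\ref{ss:ultra}. Assume $M \preccurlyeq N$ and $I' \minid S(\cA_\Delta(N))$. Then $I'$ is a minimal $G^N$-flow, and $\Aut(I')$ always denotes its automorphism group as such. It is also a $G$-flow, in general not a minimal one.

\begin{theorem} \label{thm:main}
There is a morphism of $G$-flows $\psi : I' \to I$ with the following properties.
\begin{enumerate}
\item $\psi$ is a proximal extension of $G$-flows. In particular, $I'$ has a unique minimal $G$-subflow.
\item For every $\gamma \in \Aut(I')$ there is a unique $\bar\gamma \in \Aut(I)$ with $\psi \circ \gamma = \bar\gamma \circ \psi$.
\item The map $\gamma \mapsto \bar\gamma$ is a group isomorphism $\Aut(I') \to \Aut(I)$ and a homeomorphism in the $\tau$-topologies.
\end{enumerate}
Hence the Ellis groups of $S(\cA_\Delta(M))$ and $S(\cA_\Delta(N))$ are topologically isomorphic.
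\end{theorem}

The proof rests on two propositions. The first gives a morphism $\psi$ along which all automorphisms of $I$ lift. The second says that every morphism of $G$-flows $I' \to I$ is proximal.

\subsection{Lifting automorphisms}

\begin{proposition} \label{prop:lift}
There is a morphism of $G$-flows $\psi : I' \to I$ such that for every $\alpha \in \Aut(I)$ some $\gamma \in \Aut(I')$ satisfies $\psi \circ \gamma = \alpha \circ \psi$.
\end{proposition}

\begin{proof}
By Frayne's theorem \cite[Section 4.3]{CK90}, $N$ embeds elementarily over $M$ into an ultrapower $M^{\cU}$. Write $(h_\lambda)_{\cU}$, with $h_\lambda \in G$, for the image of $h \in G^N$. In this way $G^N$ acts on $\bA^*$, extending the action of $G$. Let $\bB$ be the $G^N$-subalgebra of $\bA^*$ generated by $\bA$, let $Z = S(\bB)$, and let $\rho : Z \to I$ be the restriction.

By Proposition~\ref{prop:ultra} and Remark~\ref{rem:prox} (ii), $Z$ has a unique minimal $G$-subflow. Every $G^N$-subflow contains it, so $Z$ also has a unique minimal $G^N$-subflow $Z_0$. Fix $\zeta \in Z$ and consider the homomorphism of $G^N$-algebras $d_\zeta : \bB \to \cP(G^N)$.

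\begin{claim*}
$d_\zeta[\bB] \subseteq \cA_\Delta(N)$.
\end{claim*}

\noindent\emph{Proof of Claim.}
It suffices to consider a generator $C = [A] \cap I \in \bA$, where $A = \varphi(M;b;c)$. Let $\eta$ be the characteristic function of $d_\zeta(C)$ and let $F \subseteq G^N$ be finite. The element $\bigwedge_{h \in F} (h^{-1}C)^{\eta(h)}$ belongs to $\zeta$, so it is non-zero. Hence for $\cU$-almost all $\lambda$ the subset $\bigcap_{h \in F} (h_\lambda^{-1}A)^{\eta(h)}$ of $G$ is non-empty. As $M \preccurlyeq \fC$, for these $\lambda$ we have
\[
M \models (\exists t)(\exists z) \bigwedge_{h \in F} \varphi(h_\lambda t;b;z)^{\eta(h)}.
\]
By \L o\'s's theorem the same sentence, with $h$ in place of $h_\lambda$, holds in $N$. Since $F$ was arbitrary, there are $t_0,c_0$ in $\fC$ satisfying $\varphi(ht_0;b;c_0)^{\eta(h)}$ for all $h \in G^N$. So $d_\zeta(C) = \varphi^\dagger(N;b,e;c_0,t_0)$, which proves the claim.

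\medskip
Let $f : S(\cA_\Delta(N)) \to Z$ be the morphism of $G^N$-flows dual to $d_\zeta$. The image $f[I']$ is a minimal $G^N$-subflow, so it equals $Z_0$. Define $\psi$ as the restriction of $\rho \circ f$ to $I'$.

Take $\alpha \in \Aut(I)$. The automorphism $(C_\lambda)_{\cU} \mapsto (\alpha[C_\lambda])_{\cU}$ of $\bA^{\cU}$ commutes with $G^{\cU}$ and maps $\bA$ onto $\bA$, so it maps $\bB$ onto $\bB$. Taking images of ultrafilters, we obtain an automorphism $\tilde\alpha$ of the $G^N$-flow $Z$ with $\rho \circ \tilde\alpha = \alpha \circ \rho$. The uniqueness of $Z_0$ gives $\tilde\alpha[Z_0] = Z_0$.

Let $u' \in I'$ be an idempotent. We can now choose $q \in I'$ with $f(q) = \tilde\alpha(f(u'))$. The maps
\[
p \mapsto f(p \ast q) \qquad \text{and} \qquad p \mapsto \tilde\alpha(f(p \ast u'))
\]
are morphisms of $G^N$-flows $S(\cA_\Delta(N)) \to Z$. They agree at $\hat e$, whose orbit is dense, so they are equal. Since $p \ast u' = p$ for $p \in I'$, we get $f \circ r_q = \tilde\alpha \circ f$ on $I'$. By Lemma~\ref{lem:aut}, $\gamma := r_q$ belongs to $\Aut(I')$, and composing with $\rho$ gives $\psi \circ \gamma = \alpha \circ \psi$.
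\end{proof}

\subsection{Descent of finite patterns}

Assume $D$ is a clopen subset of a $G$-flow and $E \subseteq G$ is finite. For $\eta \in 2^E$, let
\[
D^\eta = \bigcap_{g \in E} (g^{-1}D)^{\eta(g)}.
\]
We call $\eta$ an \emph{$E$-pattern of $D$} if $D^\eta \neq \varnothing$. In the next lemma it is essential that $\varphi$ does not depend on $E$.

\begin{lemma} \label{lem:descent}
For every clopen $D \subseteq I'$ there is $\varphi \in \Delta$ with the following property: for each finite $E \subseteq G$ there is $D_E \in \bA_\varphi$ such that every $E$-pattern of $D$ is an $E$-pattern of $D_E$.
\end{lemma}

\begin{proof}
Fix $q \in I'$. Since $\cA_\Delta(N)$ is d-closed, we can write
\[
\{ a \in G^N : aq \in D \} = \varphi(N;b;c)
\]
with $\varphi \in \Delta$, $b$ from $N$ and $c$ from $\fC$. We show that this $\varphi$ works.

Fix $E$ and let $P$ be the set of $E$-patterns of $D$. As $I'$ is a minimal $G^N$-flow, there are $h_1,\ldots,h_m \in G^N$ such that for all $p \in I'$ and $\eta \in P$ we have $h_ip \in D^\eta$ for some $i$. Consider the formula
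\[
\chi(x;\bar s,y;z) := \bigwedge_{\eta \in P}\ \bigvee_{i=1}^m\ \bigwedge_{g \in E} \varphi(gs_ix;y;z)^{\eta(g)}.
\]
Its parameters are the elements of $E$, which lie in $M$. Applying the choice of $\bar h$ to $p = aq$, we see that
\begin{equation} \label{eq:cover}
\fC \models \chi(a;\bar h,b;c) \quad \text{for every } a \in G^N.
\end{equation}

The formula $\chi$ is a Boolean combination of substitution instances of $\varphi^\dagger$, so it has NIP. Choose $k \ge 2$ such that no $k$ of the formulas $\chi(a;\bar s,y;z)$, where $a \in G^{\fC}$, define independent sets of tuples $(\bar s,y,z)$. By (\ref{eq:cover}) and $N \preccurlyeq \fC$, the tuple $(\bar h,b)$ witnesses that
\[
N \models (\exists \bar s, y)(\forall x_1,\ldots,x_k)(\exists z) \bigwedge_{j=1}^k \chi(x_j;\bar s,y;z).
\]
The same sentence holds in $M$. Let $(\bar h',b')$ be a witness there.

The family of sets $\{ c' : \fC \models \chi(a;\bar h',b';c') \}$, indexed by $a \in G$, satisfies both assumptions of Fact~\ref{fact:pq}. By that fact and the saturation of $\fC$, there are finitely many tuples $c_1,\ldots,c_n$ in $\fC$ such that each set of the family contains one of them. In other words,
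\[
G = \bigcup_{l=1}^n \chi(M;\bar h',b';c_l).
\]
The $l$-th set in this union is a Boolean combination of left translates of $\varphi(M;b';c_l)$, so it lies in $\cA_\Delta(M)$. Pick $p \in I$ and $l$ such that the $l$-th set belongs to $p$, and let
\[
D_E = [\varphi(M;b';c_l)] \cap I \in \bA_\varphi.
\]
By the definition of $\chi$, for every $\eta \in P$ there is $i$ with $h_i'p \in (D_E)^\eta$. So every $\eta \in P$ is an $E$-pattern of $D_E$.
\end{proof}

For clopen $D \subseteq I'$, define a morphism of $G$-flows $\theta_D : I' \to 2^G$ by
\[
\theta_D(q) = \{ g \in G : gq \in D \}.
\]
These morphisms separate the points of $I'$.

\begin{lemma} \label{lem:factor}
For every clopen $D \subseteq I'$ there are a proximal extension of $G$-flows $Z \to I$ and a morphism $\theta : Z \to 2^G$ such that $\theta_D[I'] \subseteq \theta[Z]$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of finite subsets of $G$, and let $\cU$ be an ultrafilter on $\Lambda$ containing $\{ E : E \supseteq E_0 \}$ for every $E_0 \in \Lambda$. The sets from Lemma~\ref{lem:descent} give an element $C = (D_E)_{\cU}$ of $\bA^*$. Let $Z = S(\bA^*)$, which is a proximal extension of $I$ by Proposition~\ref{prop:ultra}, and let $\theta(\zeta) = \{ g \in G : g^{-1}C \in \zeta \}$.

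Take $q \in I'$ and let $\eta$ be the characteristic function of $\theta_D(q)$. For every $E \in \Lambda$ the restriction $\eta \restriction E$ is an $E$-pattern of $D$, hence of $D_E$. It follows that $\eta \restriction E_0$ is an $E_0$-pattern of $D_E$ whenever $E \supseteq E_0$. So the family $\{ (g^{-1}C)^{\eta(g)} : g \in G \}$ has the finite intersection property, and any $\zeta \in Z$ extending it satisfies $\theta(\zeta) = \theta_D(q)$.
\end{proof}

\begin{proposition} \label{prop:prox}
Every morphism of $G$-flows $\psi : I' \to I$ is a proximal extension.
\end{proposition}

\begin{proof}
We first show that $I'$ has only one minimal $G$-subflow. Suppose $W_1$ and $W_2$ are two of them, and take a clopen $D \subseteq I'$ containing $W_1$ and disjoint from $W_2$. Then $\theta_D[I']$ contains the fixed points $G$ and $\varnothing$ of $2^G$. In the notation of Lemma~\ref{lem:factor}, their preimages under $\theta$ are disjoint subflows of $Z$. This contradicts Remark~\ref{rem:prox} (ii).

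The map $\psi$ is onto since $I$ is minimal. Let $\pi : \beta G \to S(\cA_\Delta(M))$ be the restriction, so that $p \in \beta G$ acts on $I$ as left multiplication by $\pi(p)$. Choose a minimal left ideal $\cM$ of $\beta G$ inside the subflow $\pi^{-1}[I]$, and an idempotent $v \in \cM$.

Assume $q,q' \in I'$ and $\psi(q) = \psi(q')$. We will prove that $vq = vq'$. The sets $\cM q$ and $\cM q'$ are minimal $G$-subflows of $I'$, so they coincide. Hence $vq' = pq$ for some $p \in \cM$, and after replacing $p$ with $vp$ we may assume that $p \in v\cM$. Applying $\psi$, we get
\[
\pi(v) \ast \psi(q) = \pi(p) \ast \psi(q).
\]
By Lemma~\ref{lem:aut}, $r_{\psi(q)}$ is injective on $I$, so $\pi(v) = \pi(p)$. Thus $p$ and $v$ act in the same way on $I$.

Let $D \subseteq I'$ be clopen. Take $Z$ and $\theta$ from Lemma~\ref{lem:factor}, and $\zeta \in Z$ with $\theta(\zeta) = \theta_D(q)$. By Remark~\ref{rem:prox} (iii) we have $p\zeta = v\zeta$, whence
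\[
\theta_D(pq) = \theta(p\zeta) = \theta(v\zeta) = \theta_D(vq).
\]
As $D$ was arbitrary, $vq = pq = vq'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\psi$ from Proposition~\ref{prop:lift}. Part (i) follows from Proposition~\ref{prop:prox} and Remark~\ref{rem:prox} (ii). Points proximal under $G$ are proximal under $G^N$, so (i) and Remark~\ref{rem:prox} (i), applied to the minimal $G^N$-flow $I'$, show that for $\gamma,\gamma' \in \Aut(I')$:
\begin{equation} \label{eq:rigid}
\text{if } \psi(\gamma(q)) = \psi(\gamma'(q)) \text{ for some } q \in I', \text{ then } \gamma = \gamma'.
\end{equation}

(ii) Let $\gamma \in \Aut(I')$. Fix an idempotent $u \in I$, a point $q_0 \in I'$ with $\psi(q_0) = u$ and an ultrafilter $p \in \beta G$ extending $u$. For $q = pq_0$ we have
\[
\psi(q) = u \ast u = u \qquad \text{and} \qquad \psi(\gamma(q)) = u \ast \psi(\gamma(q_0)) =: k \in uI.
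\]
By Proposition~\ref{prop:lift} there is $\gamma' \in \Aut(I')$ with $\psi \circ \gamma' = r_k \circ \psi$. Then $\psi(\gamma'(q)) = r_k(u) = k$, so $\gamma = \gamma'$ by (\ref{eq:rigid}). Hence $\bar\gamma = r_k$ is as required. It is unique because $\psi$ is onto.

(iii) The map is a homomorphism by the uniqueness in (ii), injective by (\ref{eq:rigid}) and surjective by Proposition~\ref{prop:lift}. To compare the topologies we use Lemma~\ref{lem:aut} (ii). Let $\gamma \in \Aut(I')$, $B \subseteq \Aut(I')$ and $\bar B = \{ \bar\delta : \delta \in B \}$. The map $\psi \times \psi$ sends the graph of each $\delta \in \Aut(I')$ onto the graph of $\bar\delta$, so by compactness it sends $\Gamma_B$ onto $\Gamma_{\bar B}$. Therefore if the graph of $\gamma$ meets $\Gamma_B$, then the graph of $\bar\gamma$ meets $\Gamma_{\bar B}$.

Conversely, assume the graph of $\bar\gamma$ meets $\Gamma_{\bar B}$. Then there is $(q,q') \in \Gamma_B$ with $\psi(q') = \bar\gamma(\psi(q)) = \psi(\gamma(q))$. By (i), $pq' = p\gamma(q) = \gamma(pq)$ for some $p \in \beta G$. The point $(pq,pq')$ lies both in $\Gamma_B$ and on the graph of $\gamma$. Thus $\gamma$ is in the closure of $B$ exactly when $\bar\gamma$ is in the closure of $\bar B$.

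The final statement follows from Lemma~\ref{lem:aut}.
\end{proof}

\subsection{Applications}

\begin{corollary} \label{cor:nip}
Assume $T$ has NIP and $M,M' \models T$.
\begin{enumerate}
\item The Ellis groups of $S_{\ext,G}(M)$ and $S_{\ext,G}(M')$ are topologically isomorphic.
\item The Ellis groups of $S_G(M)$ and $S_G(M')$ are topologically isomorphic.
\end{enumerate}
\end{corollary}

\begin{proof}
Take a model $N$ containing $M$ and $M'$, and apply Theorem~\ref{thm:main} to both extensions. For (i) use Example~\ref{ex:adm} (i). For (ii) use Example~\ref{ex:adm} (ii) with $\Phi$ consisting of all formulas.
\end{proof}

The two parts concern different semigroups, since the d-closure of the algebra of definable sets can be smaller than $\Def_{\ext,G}(M)$ even in a real closed field \cite{BP23}. The same proof gives the local version.

\begin{corollary} \label{cor:local}
Assume $T$ is arbitrary and $\Phi$ is as in Example~\ref{ex:adm} (ii). Then the Ellis group of $S(\Def_\Phi(M))$ does not depend on $M$, up to topological isomorphism.

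In particular, let $A$ be a subset of a group $G$ such that $\{ gAh : g,h \in G \}$ has finite VC dimension, and let $(G,\cdot,A) \preccurlyeq (G^*,\cdot,A^*)$. If $\cA$ is the $G$-algebra generated by $A$ and $\cA^*$ is the $G^*$-algebra generated by $A^*$, then the Ellis groups of $S(\cA)$ and $S(\cA^*)$ are topologically isomorphic. \qed
\end{corollary}

For external types the minimal ideal over the smaller model can be found inside the one over the larger model.

\begin{corollary} \label{cor:copy}
Assume $T$ has NIP, $M \preccurlyeq N$, $I \minid S_{\ext,G}(M)$ and $I' \minid S_{\ext,G}(N)$. Then the unique minimal $G^M$-subflow $W$ of $I'$ is isomorphic to $I$, and every automorphism of $W$ extends uniquely to an automorphism of the $G^N$-flow $I'$.
\end{corollary}

\begin{proof}
Fix $q \in I'$. For clopen $D \subseteq I'$, the set $\theta_D(q)$ is the trace on $G^M$ of a member of $\Def_{\ext,G}(N)$. So $D \mapsto \theta_D(q)$ is a homomorphism of $G^M$-algebras $\cCO(I') \to \Def_{\ext,G}(M)$. Its dual restricts to a surjective morphism $j : I \to W$. By Lemma~\ref{lem:aut}, $\psi \circ j$ is bijective, so $\psi \restriction W$ is an isomorphism. It identifies $\gamma \restriction W$ with $\bar\gamma$ for $\gamma \in \Aut(I')$, and Theorem~\ref{thm:main} (iii) completes the proof.
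\end{proof}

Next we bound the weight. The resulting bound on the cardinality of the Ellis group of $S_{\ext,G}(M)$ is due to Stonestrom \cite{Sto26}.

\begin{corollary} \label{cor:weight}
For every admissible $\Delta$ and every model $M$, the Ellis group of $S(\cA_\Delta(M))$ has a basis of at most $|T|$ open sets, and at most $2^{|T|}$ elements.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} we may assume that $|M| \le |T|$. Take a $G$-subalgebra $\bA_0 \le \bA$ of size at most $|T|$ which, for all non-empty $U \in \bA_0$ and $\varphi \in \Delta$, contains sets $V_1,\ldots,V_n$ given by Lemma~\ref{lem:cells} for $\bA_\varphi$ and $U$. Then every element of $\bA$ has SBP over $\bA_0$. If $D \in \bA$ is non-empty, cover $I$ by translates $g_1D,\ldots,g_mD$ and choose a non-empty $V \in \bA_0$ split by none of them. Then $g_i^{-1}V \subseteq D$ for some $i$. So every non-empty open subset of $I$ contains a non-empty member of $\bA_0$.

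For $U,V \in \bA_0$, let $O_{U,V}$ be the set of automorphisms of $I$ whose graph meets $U \times V$. It is open by Lemma~\ref{lem:aut} (ii). Assume $B \subseteq \Aut(I)$ is closed and $\alpha \notin B$. Some open box $U' \times V'$ meets the graph of $\alpha$ and misses $\Gamma_B$. Choose non-empty $U,V \in \bA_0$ with $V \subseteq \alpha[U'] \cap V'$ and $U \subseteq \alpha^{-1}[V]$. Then $O_{U,V}$ contains $\alpha$ and misses $B$. Hence these sets form a basis. Distinct automorphisms have disjoint closed graphs, so the topology is $T_1$ and the bound on the cardinality follows.
\end{proof}

In an NIP theory the Ellis group of $S_{\ext,G}(M)$ is a compact Hausdorff group by \cite[Section 11]{BZ24}, a result we have not used so far. Thus a group definable in a countable NIP theory has one and the same compact metrizable Ellis group over all models.

Finally, NIP cannot be dropped from Definition~\ref{def:adm}. The following example is of the kind considered in the second scenario of \cite[Subsection 4.1]{Mal23}.

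\begin{example}
Let $M$ be an infinite vector space over $\mathbb{F}_2$ with a non-degenerate symmetric bilinear form, let $G$ be its additive group, and let $\Phi$ consist of the formula $\langle x,y \rangle = 0$. For $N \succcurlyeq M$, the flow $S(\Def_\Phi(N))$ is the compact group $\operatorname{Hom}(G^N,\mathbb{F}_2)$, on which $G^N$ acts as a dense subgroup of translations. This compact group is therefore the Ellis group of the flow. It has $2^{|N|}$ elements, so it depends on $N$.
\end{example}

\end{document}
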